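\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\sD}{\mathscr D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[An integrable bound for singular SPDEs]{An integrable bound for the Jacobian of singular stochastic partial differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

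\begin{abstract}
We extend the Cass--Litterer--Lyons estimate to renormalised heat equations with nonlinear multiplicative Gaussian noise that is correlated in time. For systems with bounded solutions, and for noise regularities down to the critical one, the logarithms of all derivatives of the solution in the initial datum and in the noise have Weibull tails. The exponent is optimal for the Jacobian. For mildly singular scalar equations, including the two-dimensional generalised parabolic Anderson model, no boundedness of the solution is needed. Under a sign condition we also obtain all negative moments of the Malliavin derivative.
\end{abstract}
\maketitle

\section{Introduction}
We consider systems of singular stochastic partial differential equations
\begin{equation}\label{eq}
\partial_t u=\Delta u+f(u)+\sigma(u)\xi,\qquad u_0\in C(\T^d;\R^n),
\end{equation}
where $\sigma(u)\xi=\sum_{i=1}^m\sigma_i(u)\xi^i$, the maps $f,\sigma_i$ belong to $C_b^\infty(\R^n;\R^n)$, and $\xi$ is a stationary Gaussian noise of parabolic regularity $-\alpha\in(-2,-1)$. Solutions are understood in the BPHZ sense. The exact hypotheses are in Sections~\ref{sec:flow} and~\ref{sec:gauss}.

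Our aim is to bound the moments of the derivatives of $u$ with respect to $u_0$ and $\xi$. Iterating the local theory gives only the exponential of a high power of the norm of the enhanced noise, which is not integrable. For rough differential equations this difficulty was resolved by Cass, Litterer and Lyons~\cite{CLL13}. Friz and Klose~\cite{FK22} state the extension of this estimate, and of its use in~\cite{CHLT15}, to singular equations as an open problem. They point in particular to the missing moments of the inverse Malliavin matrix.

The closest earlier results are the following. Local Malliavin differentiability and existence of densities, without moment bounds, were proved in~\cite{CFG17,GL20,Sch23}. A priori bounds for the scalar solution itself are due to~\cite{CFW24}, and to~\cite{ES26} in the full subcritical regime. Pathwise bounds on the linearisation were derived in~\cite{GV26} for use in the multiplicative ergodic theorem, which needs only logarithmic moments. For the scalar \emph{linear} equation, moments were obtained from the Feynman--Kac formula in~\cite{GX18,CDOT21}, in the range $\alpha<4/3$. For noise that is white in time one can use It\^o calculus, as in~\cite{MN08}. We know of no moment bound for the Jacobian of~\eqref{eq} when $\sigma$ is nonlinear and the noise is singular and correlated in time.

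We assume that the Cameron--Martin space embeds into $L^q_tL^r_x$ with $2/q+d/r<2$, and put $\nu=d/r$. If $Y$ is the norm of a derivative of $u$ of any order, Theorem~\ref{thm:main} gives, uniformly in the mollification,
\[
\PP\big(\sup|u|<K,\ \log Y>y\big)\le C\exp(-c\,y^{2-\nu}).
\]
The exponent cannot be improved (Proposition~\ref{prop:sharp}). For the standard space-time coloured noises of Example~\ref{ex}(a), which attain every regularity in $(-2,-1)$ when $d\ge2$, one has $\nu<1$. Thus all derivatives have all moments as soon as the solution is bounded, for instance for every system with compactly supported coefficients. For scalar equations we also prove an estimate without the restriction $\sup|u|<K$. It is sharp for the two-dimensional generalised parabolic Anderson model (gPAM). For that model, if $\sigma\ge0$ and $\sigma(u_0)\not\equiv0$, the Malliavin derivative has negative moments of all orders at all times (Corollary~\ref{cor}).

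The paper is arranged as follows. Section~\ref{sec:flow} shows that all derivatives of the renormalised flow map $L^r$ to $L^\infty$ at the same rate as the heat semigroup. This is the main new ingredient. The local theory does not give it directly, since $L^r$ data create a non-integrable singularity at the initial time once $\alpha+\nu\ge2$. We deduce it from bounds in the supremum norm and a locality property, with no maximum principle.

Section~\ref{sec:sol} treats the equation whose noise is translated by a function $h$. Here we use the key idea of Blessing Neam\c{t}u and Ghani Varzaneh~\cite{BGV25}, which builds on~\cite{GVR25}: the greedy points of~\cite{CLL13} should be defined by a control that carries a power of the length of the interval, so that it is compatible with parabolic smoothing. Those works concern noise depending only on time, and they translate the rough path. We do not translate the model. Instead we use the Alekseev--Gr\"obner formula~\cite{Ale61}; see~\cite{DFJS26} for a rough path version and~\cite{HM18} for a linear formula in regularity structures.

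Section~\ref{sec:gauss} concludes with Borell's inequality, as in~\cite{CLL13,BGV25}. Hilbert--Schmidt norms are handled with independent copies of the noise, following Inahama~\cite{Ina14}.

Some cases remain open. For systems with unbounded solutions we obtain only the localised estimate. For scalar equations with unbounded solutions our moment bounds require $\alpha<4-2\sqrt2$. Noises whose Cameron--Martin space does not consist of functions are not covered.

\section{Modelled distributions and the renormalised flow}\label{sec:flow}
\subsection{Notations}
\begin{enumerate}
\item We fix $T>0$, an irrational $\alpha\in(1,2)$, $q\in(1,\infty]$ and $r\in[1,\infty)$, and set
\[
\nu=\frac dr,\qquad \mu=1-\frac\nu2,\qquad \kappa=2-\nu-\frac2q .
\]
We assume $\kappa>0$, fix $0<\beta<\min\{2-\alpha,\kappa\}$ and put $\Lambda=(2-\beta)/\beta$.
\item The supremum norm on $\mathcal C=C(\T^d;\R^n)$, and the norm of multilinear maps on $\mathcal C$, are written $\|\cdot\|$. The heat semigroup is $P_t$ and its kernel is $p_t$.
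\item For $\ell>0$ let
\[
\osc_\ell g=\sup_{|x-x'|\le\ell}|g(x)-g(x')|,\qquad
|g|_\ell=\Big\|x\mapsto\sup_{B(x,\ell)}|g|\Big\|_{L^r}.
\]
For $\ell\le1$, $A\ge1$ and $\tau\ge\ell^2/2$ we have
\begin{equation}\label{amalgam}
\|g\|_{L^r}+\ell^{\nu}\|g\|\lesssim|g|_\ell,\qquad |g|_{A\ell}\lesssim A^d|g|_\ell,\qquad |P_\tau g|_\ell\lesssim\|g\|_{L^r}.
\end{equation}
The second bound follows by covering, and the third from $\sup_{B(x,\ell)}p_\tau\lesssim p_{2\tau}(x)$.
\item For smooth $w$ on $[-1,1]$ we use the Landau--Kolmogorov inequality
\begin{equation}\label{LK}
|w^{(l)}(0)|\lesssim\sup|w|+\big(\sup|w|\,\sup|w^{(2l)}|\big)^{1/2}.
\end{equation}
\item Constants may depend on the fixed parameters, on $f,\sigma,u_0$, on the bounds $M,K$ below and on the order of differentiation. They never depend on $\eps$, $\ell$ or $h$.
\end{enumerate}

\subsection{Regularity structures}
This section and the next are deterministic. We fix a realisation $\xi_\eps$ of the mollified noise and its BPHZ model $Z_\eps$~\cite{BHZ19}, with noise symbols $\Xi_i$ of homogeneity $-\alpha$. We assume that the norm of $Z_\eps$ on $[-2,T+2]\times\T^d$ is at most $M$.

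Fix $\gamma\in(\alpha,2)$. For $[s,t]\subseteq[0,T]$ with $t-s=\ell^2\le1$, let $\sD=\mathcal D^{\gamma,0}$ and $\sD^-=\mathcal D^{\gamma-\alpha,-\alpha}$ be the spaces of modelled distributions on $(s,t]\times\T^d$ with a singularity at time $s$~\cite[Definition 6.2]{Hai14}. They take values in sectors of regularity $0$ and $-\alpha$ respectively. Let $[U]$ be the norm of $U\in\sD$ with the supremum of the $\mathbf 1$-component omitted. We use the following known facts.

\begin{itemize}
\item[\textbf{(F1)}] The products $\sD\times\sD\to\sD$ and $\sD\times\sD^-\to\sD^-$ are bounded. So are multiplication by $\Xi_i$ and truncation, as maps $\sD\to\sD^-$. For $F\in C_b^\infty$, the norm of $F(U)$ in $\sD$ is bounded in terms of $[U]$. See~\cite[Propositions 6.12, 6.13]{Hai14}. In the proof of the latter, the size of the $\mathbf 1$-component is used only to bound the derivatives of $F$; compare~\cite{ES26}.
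\item[\textbf{(F2)}] Integration against the heat kernel from time $s$ lifts to a linear map $\mathcal P:\sD^-\to\sD$ of norm $O(\ell^\beta)$~\cite[Theorem 7.1, Lemma 7.3]{Hai14}.
\item[\textbf{(F3)}] If $H\in\sD^-$ vanishes over an open set $O\subseteq\T^d$, so does its reconstruction $\mathcal RH$. By the definition of $\mathcal P$, the restriction of $\mathcal PH$ to $(s,t]\times O$ is then the Taylor jet of $p*\mathcal RH$. If $Q$ is a smooth kernel supported in $[0,1]\times\T^d$, the jet of $Q*\mathcal RH$ has norm $\lesssim\|Q\|_{C^{k_0}}\|H\|_{\sD^-}$ in $\sD$, for a fixed $k_0$~\cite[Proposition 6.9, proof of Lemma 7.3]{Hai14}.
\item[\textbf{(F4)}] Let $\mathbf Pg$ be the Taylor jet of $(\rho,x)\mapsto P_{\rho-s}g(x)$, and let $\mathcal F(U)=f(U)+\sum_i\sigma_i(U)\Xi_i$. If $U=\mathbf Pg+\mathcal P\mathcal F(U)$, then by~\cite{BCCH21} its $\mathbf 1$-component solves
\begin{equation}\label{ren}
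\partial_tu=\Delta u+f(u)+\sigma(u)\xi_\eps+c_\eps(u)+b_\eps(u)\nabla u,\qquad u_s=g .
\end{equation}
The counterterm is a finite sum over trees of negative homogeneity. Each summand is a deterministic BPHZ constant times a product containing one derivative, of order $\ge0$, of $\sigma_i$ for each $\Xi_i$ in the tree. As $\alpha<2$, at most one factor $\nabla u$ occurs and $f$ does not occur. Each summand of $c_\eps$ contains an undifferentiated $\sigma_i$, coming from a leaf.
\end{itemize}

For fixed $\eps$, equation~\eqref{ren} is classical with bounded smooth coefficients. It generates a global smooth flow $S_{t,s}$ on $\mathcal C$. We write $E_{t,s}=S_{t,s}-P_{t-s}$ and fix $\delta=\beta/(2d)$.

\begin{lemma}\label{lem:local}
For every $K$ there is $\ell_0(K)\in(0,1/4]$ such that the following holds if $\ell=\sqrt{t-s}\le\ell_0(K)$ and $\osc_\ell g\le K$.
\begin{enumerate}
\item $\|E_{t,s}(g)\|\le1$, and $\|D^kE_{t,s}(g)\|\lesssim\ell^\beta$ for every $k\ge0$.
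\item If $\varphi\in\mathcal C$ vanishes on $B(x,\ell^{1-\delta})$, then $|DE_{t,s}(g)\varphi(x)|\lesssim\ell^{2d+2}\|\varphi\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $|g(x)-g(x')|\le K(1+|x-x'|/\ell)$. Hence derivatives of $P_\tau g$ of parabolic order $j\ge1$ are $O(K\tau^{-j/2})$ for $\tau\le\ell^2$. This gives $[\mathbf Pg]\lesssim K$, and likewise $\|\mathbf P\varphi\|_{\sD}\lesssim\|\varphi\|$.

Taylor's formula for $F(U+V)$ holds pointwise in the truncated algebra. By (F1), $\mathcal F:\sD\to\sD^-$ is therefore smooth, and $\mathcal F$ and its derivatives are bounded on the sets $\{[U]\le C\}$. By (F2), for small $\ell_0$ the map $V\mapsto\mathcal P\mathcal F(\mathbf Pg+V)$ is a $\frac12$-contraction of the unit ball, and its fixed point is $O(\ell^\beta)$. By the implicit function theorem it is smooth in $g$.

Put $U=\mathbf Pg+V$ and $\mathcal A=\mathcal PD\mathcal F(U)$. Differentiating $k$ times in $g$ shows that $(1-\mathcal A)D^kV$ is the image under $\mathcal P$ of terms involving only lower derivatives of $V$. By induction $D^kV=O(\ell^\beta)$. Now take the $\mathbf 1$-component at time $t$.

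(2) Let $\|\varphi\|=1$ and $\varrho=\ell^{1-\delta}$. The derivative $\Phi=DU(g)\varphi$ is $O(1)$ in $\sD$ and solves $\Phi=\mathbf P\varphi+\mathcal A\Phi$. Fix an integer $L\ge(2d+2)/\beta$. Choose cut-offs $\eta_0,\dots,\eta_L$ supported in $B(x,\varrho/2)$, with $|\nabla^k\eta_j|\lesssim\varrho^{-k}$, such that $\eta_0(x)=1$ and $\eta_{j+1}=1$ within distance $c\varrho$ of $\operatorname{supp}\eta_j$. Since $\varrho\ge\ell$, their jets are $O(1)$ in $\sD$. Write
\[
\eta_j\Phi=\eta_j\mathbf P\varphi+\eta_j\mathcal A\big((1-\eta_{j+1})\Phi\big)+\eta_j\mathcal A(\eta_{j+1}\Phi).
\]
By (F3), the first two terms involve the heat kernel only at times $\le\ell^2$ and distances $\ge c\varrho$. There it agrees with a smooth kernel $Q$, obtained by cutting $p$ off to times $\le2\ell^2$ and distances $\ge c\varrho/2$. Every derivative of $Q$ is $O(\ell^{-C}\exp(-c'\ell^{-2\delta}))$. Consequently
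\[
\|\eta_j\Phi\|_{\sD}\lesssim\ell^{2d+2}+\ell^\beta\|\eta_{j+1}\Phi\|_{\sD}.
\]
After $L$ iterations, $|DS_{t,s}(g)\varphi(x)|\le\|\eta_0\Phi\|_{\sD}\lesssim\ell^{2d+2}$. The same bound holds for $P_{t-s}\varphi(x)$.
\end{proof}

\subsection{Smoothing estimate}
We now replace the supremum norm of one argument by its $L^r$ norm.

\begin{theorem}\label{thm:smooth}
Let $\ell=\sqrt{t-s}\le\ell_0(K+4)$ and $\osc_\ell g\le K$. For $k\ge1$ and $\varphi,g_2,\dots,g_k\in\mathcal C$ with $\|g_i\|\le1$,
\begin{equation}\label{smooth0}
\big|D^kE_{t,s}(g)[\varphi,g_2,\dots,g_k]\big|_\ell\lesssim\ell^{\beta/2}\|\varphi\|_{L^r}.
\end{equation}
In particular, for $0\le\tau\le T$,
\begin{equation}\label{smooth}
\big\|P_\tau D^kS_{t,s}(g)[\varphi,g_2,\dots,g_k]\big\|\lesssim(\tau+t-s)^{-\nu/2}\|\varphi\|_{L^r},
\end{equation}
and for $k\ge2$ the right-hand side can be multiplied by $\ell^{\beta/2}$.
\end{theorem}
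\begin{proof}
By polarisation we may take $g_2=\dots=g_k=g'$ with $\|g'\|\le1$. For $|\theta|\le1$ and $a\in[s,t]$ put $v_a^\theta=S_{a,s}(g+\theta g')$. By Lemma~\ref{lem:local}, $\osc_\ell v^\theta_a\le K+4$, and all $\theta$-derivatives of $v_a^\theta$ are $O(1)$.

\textbf{Step one:} Let $[a,b]\subseteq[s,t]$, $\lambda=\sqrt{b-a}$ and $B^\theta_{b,a}=DE_{b,a}(v_a^\theta)$. The chain rule gives $\|\partial_\theta^lB_{b,a}^\theta\|\lesssim\lambda^\beta$ for all $l\ge0$. If $\psi$ vanishes on $B(x,\lambda^{1-\delta})$, we apply Lemma~\ref{lem:local}(2) and~\eqref{LK} to $\theta\mapsto B^\theta_{b,a}\psi(x)$. Its derivatives at $0$ are then $O(\lambda^{d+1}\|\psi\|)$. Splitting a general $\psi$ with a continuous cut-off, we get at $\theta=0$
\[
|\partial_\theta^lB^\theta_{b,a}\psi(x)|\lesssim\lambda^\beta\sup_{B(x,2\lambda^{1-\delta})}|\psi|+\lambda^{d+1}\|\psi\|.
\]
Since $\delta d=\beta/2$ and $\nu\le d$, it follows from~\eqref{amalgam} that
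\begin{equation}\label{onescale}
|\partial_\theta^lB^\theta_{b,a}\psi|_{2\lambda}\lesssim\lambda^\beta|\psi|_{4\lambda^{1-\delta}}+\lambda^{d+1}\|\psi\|\lesssim\lambda^{\beta/2}|\psi|_\lambda .
\end{equation}

\textbf{Step two:} Put $\ell_i=2^{-i/2}\ell$, $t_i=s+\ell_i^2$ and $\varphi_i^\theta=DS_{t_i,s}(g+\theta g')\varphi$. The flow property gives $\varphi_j^\theta=(P_{t_j-t_{j+1}}+B^\theta_{t_j,t_{j+1}})\varphi_{j+1}^\theta$. Therefore
\begin{equation}\label{tele}
\varphi_i^\theta-P_{t_i-s}\varphi=\sum_{j\ge i}P_{t_i-t_j}B^\theta_{t_j,t_{j+1}}\varphi^\theta_{j+1}.
\end{equation}
Indeed, the remainder after the terms $j<J$ is $P_{t_i-t_J}DE_{t_J,s}(g+\theta g')\varphi$, which tends to zero with all its $\theta$-derivatives.

Let $a_i=\sum_{l<k}|\partial_\theta^l\varphi_i^\theta|_{\ell_i}$, evaluated at $\theta=0$. This sequence is bounded, by Lemma~\ref{lem:local}(1). Note that $t_j-t_{j+1}=\ell_{j+1}^2$, and that $t_i-t_j\ge\ell_i^2/2$ for $j>i$. We estimate the term $j=i$ of~\eqref{tele} by~\eqref{onescale}, and the other terms by~\eqref{amalgam} and~\eqref{onescale}. This gives
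\[
a_i\le\bar a_i:=C\|\varphi\|_{L^r}+C\sum_{j\ge i}\ell_j^{\beta/2}a_{j+1}.
\]
Now $\bar a_i\le(1+C\ell_i^{\beta/2})\bar a_{i+1}$ and $\bar a_i\to C\|\varphi\|_{L^r}$. Hence $\sup_ia_i\lesssim\|\varphi\|_{L^r}$. Inserting this into the $(k-1)$-th derivative of~\eqref{tele} with $i=0$ proves~\eqref{smooth0}.

Finally, \eqref{smooth} follows from $\|P_\tau\psi\|\lesssim\min\{\ell^{-\nu},\tau^{-\nu/2}\}|\psi|_\ell$, the usual bound for $P_{\tau+t-s}\varphi$, and $D^kS=D^kE$ for $k\ge2$.
\end{proof}

\section{Solution theory for the translated equation}\label{sec:sol}
Let $h:[0,T]\times\T^d\to\R^m$ be smooth and let $R\ge1+\|h\|_{L^q([0,T];L^r)}$. We denote by $\Psi_{t,s}$ the flow of~\eqref{ren} with $\xi_\eps+h$ in place of $\xi_\eps$ and with the same counterterms. We put $u_t=\Psi_{t,0}(u_0)$ and $J_{t,s}=D\Psi_{t,s}(u_s)$. The maps $S$ and $E$ still refer to $h=0$.

\begin{lemma}\label{lem:AG}
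Let $s<t$, $\ell>0$ and $t_j=\min\{s+j\ell^2,t\}$. For $\rho\in[t_j,t_{j+1})$ write $\rho^+=t_{j+1}$. Every solution of the translated equation on $[s,t]$ satisfies
\begin{equation}\label{AG}
u_t=P_{t-s}u_s+\sum_{j:\,t_j<t}P_{t-t_{j+1}}E_{t_{j+1},t_j}(u_{t_j})+\int_s^tP_{t-\rho^+}DS_{\rho^+,\rho}(u_\rho)[\sigma(u_\rho)h_\rho]\dd\rho .
\end{equation}
\end{lemma}
\begin{proof}
Let $[a,b]=[t_j,t_{j+1}]$ and $a<\rho<\rho'<b$. Since $u_\rho$ is smooth,
\[
u_{\rho'}-S_{\rho',\rho}(u_\rho)=(\rho'-\rho)\sigma(u_\rho)h_\rho+o(\rho'-\rho).
\]
As $S_{b,\rho}=S_{b,\rho'}\circ S_{\rho',\rho}$, the map $\rho\mapsto S_{b,\rho}(u_\rho)$ has the continuous right derivative $DS_{b,\rho}(u_\rho)[\sigma(u_\rho)h_\rho]$. Integrate over $[a,b]$, apply $P_{t-b}$ and sum over $j$.
\end{proof}

The next definition is the counterpart of the weighted controls of~\cite{GVR25,BGV25}.

\begin{definition}\label{def:greedy}
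For $[a,b]\subseteq[0,T]$ let
\[
W_h(a,b)=(b-a)^{1-\frac1{q\mu}}\Big(\int_a^b\|h_\rho\|_{L^r}^q\dd\rho\Big)^{\frac1{q\mu}},\qquad
W(a,b)=(b-a)\ell^{\beta-2}+W_h(a,b).
\]
For $q=\infty$ we set $W_h(a,b)=(b-a)\|h\|_{L^\infty([0,T];L^r)}^{1/\mu}$. Given $\chi>0$, the greedy points of $[a,b]$ are $\tau_0=a$ and $\tau_{i+1}=\sup\{\tau\in[\tau_i,b]:W(\tau_i,\tau)\le\chi\}$. The number of steps needed to reach $b$ is denoted by $N$.
\end{definition}

Since $q\mu>1$, H\"older's inequality shows that the continuous function $W$ is superadditive, and that
\begin{equation}\label{control}
\int_a^b(b-\rho)^{-\nu/2}\|h_\rho\|_{L^r}\dd\rho\lesssim W_h(a,b)^\mu .
\end{equation}
In particular $N\le1+W(a,b)/\chi$. Moreover $W_h(0,t)\le(t^{\kappa/2}R)^{1/\mu}$.

\begin{theorem}\label{thm:path}
For every $K$ there is $\ell_1>0$ with the following property. If $\ell\le\ell_1$ and $\osc_\ell u_\rho\le K$ for all $\rho\le t$, then for every $k\ge1$
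\[
\sup_{\tau\le t}\log\|D^k\Psi_{\tau,0}(u_0)\|\le C_k\Big(1+\ell^{\beta-2}+(t^{\kappa/2}R)^{1/\mu}\Big).
\]
\end{theorem}
\begin{proof}
\textbf{Step one:} Take $\ell_1\le\ell_0(K+4)$. Let $[a,b]\subseteq[0,t]$ satisfy $W(a,b)\le\chi\le1$, and put $y_k=\sup_{\tau\in[a,b]}\|D^k\Psi_{\tau,a}(u_a)\|$, which is finite. Formula~\eqref{AG} on $[a,\tau]$ holds for every initial value, so we may differentiate it at $u_a$.

The sum has at most $1+(b-a)\ell^{-2}$ terms, and every derivative of $E_{t_{j+1},t_j}$ at $u_{t_j}$ is $O(\ell^\beta)$. Every derivative of
\[
g\mapsto P_{\tau-\rho^+}DS_{\rho^+,\rho}(g)[\sigma(g)h_\rho]
\]
is a sum of terms in which exactly one argument contains $h_\rho$. By~\eqref{smooth}, its norm at $u_\rho$ is $O((\tau-\rho)^{-\nu/2}\|h_\rho\|_{L^r})$. With $\Theta=\ell^\beta+\chi+\chi^\mu$, the chain rule and~\eqref{control} give
\[
y_1\le1+C_*\Theta y_1,\qquad y_k\le C_*\Theta y_k+C_k(1+y_1+\dots+y_{k-1})^k\quad(k\ge2).
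\]
The constant $C_*$ does not depend on $k$, because $D^k\Psi$ is paired only with first derivatives of the outer maps. Choose $\ell_1$ and $\chi$ such that $C_*\Theta\le1/2$. By induction $y_k\lesssim1$ for all $k$.

\textbf{Step two:} The map $\Psi_{\tau,0}$ is the composition of the $N\le1+W(0,t)/\chi$ maps associated with the greedy intervals of $[0,\tau]$. Fix $k$. Suppose that after $i$ steps the $j$-th derivative is at most $A^{ji}$ for $1\le j\le k$. By Fa\`a di Bruno's formula and Step one, it is at most $C_kA^{ji}$ after $i+1$ steps. For $A\ge\max\{1,C_k\}$ the induction closes, so $\|D^k\Psi_{\tau,0}(u_0)\|\le A^{kN}$.
\end{proof}

\begin{remark}
Let $q=2$ and $\nu<1$. The unweighted control $\int\|h_\rho\|_{L^r}^2\dd\rho$ would bound the number of steps by $CR^2$, and steps of equal length would give $CR^{2/(1-\nu)}$. The weighted control gives $CR^{2/(2-\nu)}$. Only this bound is $o(R^2)$, as needed for moments of all orders.
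\end{remark}

For scalar equations an admissible scale $\ell$ can always be found. The comparison with solutions started from constants in the next proof is the idea of~\cite{ES26}.

\begin{proposition}\label{prop:scalar}
Let $n=1$. Then $\sup_{t\le T}\|u_t\|\lesssim R^\Lambda$. Moreover $\sup_{t\le T}\osc_\ell u_t\le1$ for $\ell=cR^{-\Lambda/\beta}$, if $c$ is small enough.
\end{proposition}
\begin{proof}
Let $\ell\le\ell_0(5)$, and let $w$ solve the translated equation with $\osc_\ell w_\rho\le1$ on $[s,t]$. We claim that
\begin{align}
\|w_t-P_{t-s}w_s\|&\lesssim R+(t-s)\ell^{\beta-2},\label{sup}\\
\osc_\ell(w_t-P_{t-s}w_s)&\le C_0\big(\ell^{\beta-1}\sqrt{t-s}+\ell^\beta R\big).\label{osc}
\end{align}
The first bound follows from~\eqref{AG}, Lemma~\ref{lem:local}, \eqref{smooth} and~\eqref{control}. For the second we use $\osc_\ell P_\tau\psi\lesssim\ell(\ell^2+\tau)^{-1/2}\|P_{\tau/2}\psi\|$. The sum in~\eqref{AG} then contributes $O(\ell^\beta(1+\sqrt{t-s}/\ell))$. The integrand contributes $O(\ell^\beta(t-\rho)^{-(\nu+\beta)/2}\|h_\rho\|_{L^r})$, and its integral is $O(\ell^\beta R)$ because $\beta<\kappa$.

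Put $\tau_\ell=(4C_0)^{-2}\ell^{2-2\beta}$. If $t-s\le\tau_\ell$ and $C_0\ell^\beta R\le1/4$, the right-hand side of~\eqref{osc} is at most $1/2$.

First take $\ell=cR^{-1/\beta}$ with $c$ small, and let $w_s$ be any constant. By~\eqref{osc} and continuity, $\osc_\ell w$ cannot reach $1$ by time $s+\tau_\ell$. By~\eqref{sup}, $w$ moves by $O(R)$ during this time. We compare $u$ with the solutions started from $\pm\|u_s\|$ and iterate. This gives
\[
\sup_{t\le T}\|u_t\|\le\|u_0\|+CR(1+T/\tau_\ell)\lesssim R^{\Lambda}.
\]

Now take $\ell=cR^{-\Lambda/\beta}$, with $c$ so small that $\osc_\ell u_0\le1/4$. Suppose there is a first time $t$ with $\osc_\ell u_t=1$, and let $s=\max\{0,t-\tau_\ell\}$. If $s=0$, then $\osc_\ell P_{t}u_0\le1/4$. If $s>0$, then
\[
\osc_\ell P_{\tau_\ell}u_s\lesssim\ell\tau_\ell^{-1/2}R^\Lambda\lesssim\ell^\beta R^\Lambda=c^\beta,
\]
so this oscillation is also at most $1/4$ for small $c$. In both cases~\eqref{osc} gives $\osc_\ell u_t\le3/4$, a contradiction.
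\end{proof}

We also need a lower bound. Positivity is spread step by step, as in the Mueller-type argument of~\cite{CFG17}. A convexity argument then reduces the dependence on $R$.

\begin{proposition}\label{prop:lower}
Let $n=1$, $t\in(0,T]$, $K>0$ and let $B$ be a ball. There are $\ell_2,C>0$ with the following property. If $\ell\le\ell_2$, $\osc_\ell u_\rho\le K$ for $\rho\le t$, and $\lambda\in[\ell^{\beta/2},1]$, then
\[
-\log J_{t,s}\psi(x)\le C\lambda^{-1}\big(\ell^{\beta-2}+(\lambda R)^{1/\mu}\big)
\]
for all $s\in(0,t/2]$, $x\in\T^d$ and continuous $\psi\ge\mathbf 1_B$.
\end{proposition}
\begin{proof}
Let $J^z$ be the evolution family of the linearised equation along $u$ in which the potential $\sigma'(u)h$ is multiplied by $z$. Thus $J^1=J$. These operators preserve positivity, so we may assume $\psi\le1$. Put $L=\ell^{\beta-2}+(\lambda R)^{1/\mu}$.

The proof of Lemma~\ref{lem:AG} applies to the pair $(u_\rho,\phi_\rho)$ with $\phi_\rho=J^z_{\rho,a}\varphi$, whose unperturbed flow is $(g,\varphi)\mapsto(S(g),DS(g)\varphi)$. It yields the differentiated form of~\eqref{AG} on $[a,b]$, with integrand
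\[
P_{b-\rho^+}\Big(D^2S_{\rho^+,\rho}(u_\rho)[\sigma(u_\rho)h_\rho,\phi_\rho]+z\,DS_{\rho^+,\rho}(u_\rho)[\sigma'(u_\rho)h_\rho\phi_\rho]\Big).
\]
For $|z|\le\lambda$, Theorem~\ref{thm:smooth} bounds this by $C\lambda(b-\rho)^{-\nu/2}\|h_\rho\|_{L^r}\|\phi_\rho\|$. Hence Step one of Theorem~\ref{thm:path} applies with $W_{\lambda h}$ in place of $W_h$. On every subinterval $[a,b]$ of the resulting $O(L)$ greedy intervals, it gives $\|J^z_{b,a}-P_{b-a}\|\lesssim\ell^\beta+\chi+\chi^\mu$.

There is $c_d\in(0,1)$ such that $P_\tau\mathbf 1_{B(x_0,\varrho)}\ge c_d$ on $B(x_0,\varrho+\sqrt\tau)$ whenever $\varrho\ge\sqrt\tau$. Choose $\ell_2$ and $\chi$ such that $\|J^z_{b,a}-P_{b-a}\|\le c_d/2$. In particular $J^{-\lambda}_{t,s}\psi\le e^{CL}$.

Next, add $O(1)$ points to the partition so that all steps have length at most $\tau_*$. Here $\sqrt{\tau_*}$ is smaller than the radius of $B$, and $t/(2\sqrt{\tau_*})>\operatorname{diam}\T^d$. A step of length $\tau$ maps a function between $\mathbf 1_{B(x_0,\varrho)}$ and $1$ to a function above $\frac{c_d}2\mathbf 1_{B(x_0,\varrho+\sqrt\tau)}$. We normalise, truncate at $1$ and repeat. The radius grows in total by at least $(t-s)/\sqrt{\tau_*}$. Therefore $J^0_{t,s}\psi\ge e^{-CL}$ on $\T^d$.

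By the Feynman--Kac formula and H\"older's inequality, $z\mapsto\log J^z_{t,s}\psi(x)$ is convex. Thus
\[
\lambda\log J^1_{t,s}\psi(x)\ge(1+\lambda)\log J^0_{t,s}\psi(x)-\log J^{-\lambda}_{t,s}\psi(x)\ge-3CL.\qedhere
\]
\end{proof}

\section{Gaussian noise}\label{sec:gauss}
Let $\xi$ be a centred stationary Gaussian noise on $\R\times\T^d$ with independent components, realised on its canonical space. We write $\cH$ for its Cameron--Martin space and $\mathcal K$ for the unit ball of $\cH$. For $\eps\in(0,1]$, let $\xi_\eps$ be its convolution with a parabolically rescaled nonnegative mollifier supported in the unit ball. The solution of~\eqref{ren} started from $u_0$ is $u^\eps$. The maximal solution for the limiting model is $u^0$.

\begin{assumption}\label{ass}
\begin{enumerate}
\item For any finite number of independent copies of $\xi$, the joint BPHZ models converge in probability as $\eps\to0$, and their norms are tight over $\eps\in(0,1]$.
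\item $\|h\|_{L^q([-1,T+1];L^r)}\lesssim\|h\|_{\cH}$ for all $h\in\cH$.
\end{enumerate}
\end{assumption}

\begin{example}\label{ex}
(a) Let $\xi^i=(1-\partial_t^2+\Delta^2)^{-\varsigma/4}\zeta^i$, where the $\zeta^i$ are space-time white noises, $\varsigma\ge0$ and $\nu=d/2-\varsigma\in(0,1)$. Condition (1) holds for $\alpha$ slightly larger than $1+\nu$, by the BPHZ theorem~\cite{CH16,HS24}. Its power-counting hypotheses reduce here to $\alpha<\min\{2,\frac{d+6}4,\frac{d+4}3\}$, which is satisfied. Since $\cH\subseteq L^2_tH^\varsigma_x\subseteq L^2_tL_x^{d/\nu}$, condition (2) holds with $q=2$. Any $\beta<1-\nu$ is admissible.

(b) For gPAM, $\xi$ is a white noise on $\T^2$ that is constant in time. Condition (1) holds for $\alpha$ slightly larger than $1$ by~\cite[Section 10.4]{Hai14}; mixed terms obey the same kernel bounds. Here $\cH=L^2(\T^2)$, $q=\infty$ and $\nu=\kappa=1$. Both $\beta$ and $\Lambda$ can be taken arbitrarily close to $1$.
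\end{example}

\begin{theorem}[Borell, see {\cite[Theorem 4.3]{Led96}}]\label{borell}
If $A$ is compact and $\PP(A)\ge1/2$, then $\PP(A+y\mathcal K)\ge1-e^{-y^2/2}$ for all $y\ge0$.
\end{theorem}

\begin{lemma}\label{lem:dec}
There are constants $M,C,c$ and random variables $R_\eps$ with $\PP(R_\eps>y)\le Ce^{-cy^2}$ such that almost every $\omega$ can be written as $\omega_0+h$, where
\[
\|Z_\eps(\omega_0)\|\le M,\qquad h\in\cH,\qquad 1+\|h_\eps\|_{L^q([0,T];L^r)}\le R_\eps .
\]
\end{lemma}
\begin{proof}
By tightness there are $M$ and compact sets $A_\eps\subseteq\{\|Z_\eps\|\le M\}$ with $\PP(A_\eps)\ge1/2$. Put $R_\eps=1+C\min\{y:\omega\in A_\eps+y\mathcal K\}$. The claim follows from Theorem~\ref{borell}, Assumption~\ref{ass}(2) and Young's inequality.
\end{proof}

The counterterms are deterministic, so $u^\eps(\omega)$ solves the equation for $\omega_0$ translated by $h_\eps$. All of Section~\ref{sec:sol} therefore applies with $R=R_\eps$. Let $\mathbf D$ denote differentiation in the directions of $\cH$, and set
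\[
\mathcal J_k^\eps(t)=\sup_{\tau\le t}\|D_{u_0}^ku^\eps_\tau\|,\qquad
\mathcal M_k^\eps(t)=\sup_{\tau\le t,\,x\in\T^d}\|\mathbf D^ku_\tau^\eps(x)\|_{\cH^{\otimes k}\otimes\R^n}.
\]

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold, and let $k\ge1$ and $K>0$. There are $C,c>0$ such that the following holds for all $t\in(0,T]$ and $y\ge C$. Let $Y=\mathcal J_k^\eps(t)$ with $\eps\in[0,1]$, or $Y=\mathcal M_k^\eps(t)$ with $\eps\in(0,1]$. Then
\begin{equation}\label{main1}
\PP\Big(\sup_{\tau\le t}\|u^\eps_\tau\|<K,\ \log Y>y\Big)\le C\exp\big(-c\,t^{-\kappa}y^{2-\nu}\big).
\end{equation}
If $n=1$, then moreover
\begin{equation}\label{main2}
\PP(\log Y>y)\le C\exp\big(-c\,t^{-\kappa}y^{2-\nu}\big)+C\exp\big(-c\,y^{2/\Lambda^2}\big).
\end{equation}
\end{theorem}
\begin{proof}
\textbf{Step one:} Let $\eps>0$ and $Y=\mathcal J_k^\eps(t)$. On the event in~\eqref{main1} all oscillations are at most $2K$. Theorem~\ref{thm:path} with $\ell=\ell_1$ gives
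\[
\log Y\le C\big(1+(t^{\kappa/2}R_\eps)^{1/\mu}\big).
\]
For large $y$, the inequality $\log Y>y$ thus forces $R_\eps^2\ge c\,t^{-\kappa}y^{2-\nu}$. This proves~\eqref{main1}. For $n=1$ we take $\ell$ from Proposition~\ref{prop:scalar}. This adds the term $\ell^{\beta-2}\lesssim R_\eps^{\Lambda^2}$ and proves~\eqref{main2}.

\textbf{Step two:} Let $Y=\mathcal M_k^\eps(t)$, and let $\xi^{(1)},\dots,\xi^{(k)}$ be independent copies of $\xi$ with joint law $\PP'$. The value $u^\eps_\tau(x)$ is a smooth function of $\xi_\eps\in C([0,T]\times\T^d;\R^m)$. Let $X(\tau,x)$ be its $k$-th derivative in the directions $\xi^{(1)}_\eps,\dots,\xi^{(k)}_\eps$. Expanding the copies in an orthonormal basis of $\cH$ gives $\mathbb E'|X(\tau,x)|^2=\|\mathbf D^ku^\eps_\tau(x)\|^2$. By hypercontractivity and the Paley--Zygmund inequality,
\[
\PP'\Big(|X(\tau,x)|\ge\tfrac12\|\mathbf D^ku^\eps_\tau(x)\|\Big)\ge c_k>0 .
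\]
By Fubini's theorem it suffices to prove the two estimates for $\sup_{\tau\le t,x}|X(\tau,x)|$ under $\PP\otimes\PP'$.

Take $\vartheta\in C_c^\infty(\R)$ equal to the identity near $0$, and consider
\[
\partial_tu=\Delta u+f(u)+\sigma(u)\xi+\sum_{i=1}^k\vartheta(\theta_i)\sigma(u)\xi^{(i)},\qquad\partial_t\theta=\Delta\theta .
\]
This is a system of the form~\eqref{eq}. If $\theta$ starts from a small constant, it stays constant. The joint law is invariant under $\xi^{(i)}\mapsto-\xi^{(i)}$, so the BPHZ constant of a tree vanishes unless each copy occurs in it an even number of times. By (F4), the counterterm is that of~\eqref{ren} plus terms that each contain a factor $\theta_i^2$. Such terms do not affect $\partial_{\theta_1}\cdots\partial_{\theta_k}u$ at $\theta=0$, which therefore equals $X$.

Hence $X$ is a $k$-th derivative of the enlarged flow in its initial datum, along the trajectory $(u^\eps,0)$. This trajectory has the same oscillations as $u^\eps$. For $n=1$ they are still controlled by Proposition~\ref{prop:scalar}, applied to the original equation. Step one, with Lemma~\ref{lem:dec} for the joint noise, now gives both estimates.

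\textbf{Step three:} Let $\eps\to0$ along a sequence on which the models converge almost surely. The fixed point in Lemma~\ref{lem:local}(1) exists for every admissible model. It is locally Lipschitz in the model, uniformly over bounded sets of data~\cite[Theorem 7.8]{Hai14}. Suppose that $u^0$ exists on $[0,t]$. Concatenating finitely many local steps, we see that near $u_0$ the solution maps on $[0,t]$ converge uniformly, and that their derivatives of each order are uniformly bounded. By~\eqref{LK} and polarisation, $\mathcal J_k^\eps(t)\to\mathcal J^0_k(t)$. Fatou's lemma gives~\eqref{main1} for $\eps=0$.

The solution $u^0$ can cease to exist only through blow-up of its supremum norm. For $n=1$ this is excluded by the bound $\sup_\tau\|u_\tau^\eps\|\lesssim R_\eps^\Lambda$. Hence~\eqref{main2} passes to the limit as well.
\end{proof}

We call the equation \emph{confined} if $\sup_{\eps}\sup_{t\le T}\|u_t^\eps\|$ is bounded by a deterministic constant. By (F4) and the maximum principle for $|u|^2$, this holds if $\sigma$ has compact support and $f(z)\cdot z\le0$ for large $|z|$. By comparison, it also holds if $n=1$ and $u_0$ lies between two common zeros of $f$ and $\sigma$. Below, $\mathbb D^{k,p}$ denotes the Malliavin--Sobolev space.

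\begin{corollary}\label{cor}
Let Assumption~\ref{ass} hold. Suppose that the equation is confined, or that $n=1$ and $\beta>2\sqrt2-2$.
\begin{enumerate}
\item If $\nu<1$, then $\mathcal J^0_k(t)\in L^p$ and $u^0_t(x)\in\mathbb D^{k,p}$ for all $k\ge1$, $1<p<\infty$ and $t\le T$. If $\nu=1$, the same holds for $t\le t_{k,p}$, with some $t_{k,p}>0$.
\item Let $n=1$ and $\nu\le1$. Assume that $\sigma_1(u^\eps)\ge0$ for all $\eps$, that $\sigma_1(u_0)\not\equiv0$, and that some $e\in\cH$ equals $(1,0,\dots,0)$ on $[-1,T+1]\times\T^d$, as in both examples. Then, for all $t\in(0,T]$ and $x\in\T^d$, the limit in probability
\[
v=\lim_{\eps\to0}\langle\mathbf Du_t^\eps(x),e\rangle
\]
is positive and satisfies $\mathbb E\,v^{-p}<\infty$ for every $p>0$.
\end{enumerate}
\end{corollary}
\begin{proof}
The condition on $\beta$ is equivalent to $\Lambda^2<2$.

(1) For the stated times, Theorem~\ref{thm:main} bounds $\mathcal J_j^\eps(t)$ and $\mathcal M_j^\eps(t)$, $j\le k$, in $L^p$ uniformly in $\eps$. All moments of $u^\eps_t(x)$ are uniformly bounded, so $u_t^\eps(x)\to u^0_t(x)$ in $L^p$. A bounded sequence in $\mathbb D^{k,p}$ that converges in $L^p$ has its limit in $\mathbb D^{k,p}$~\cite[Lemma 1.5.3]{Nua06}.

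(2) The limit exists by Step three above, applied to the system with drift $f(u)+\vartheta(\theta)\sigma_1(u)$. For $\eps>0$, Duhamel's formula gives
\[
v^\eps:=\langle\mathbf Du_t^\eps(x),e\rangle=\int_0^tJ_{t,s}[\sigma_1(u^\eps_s)](x)\dd s,
\]
and the integrand is nonnegative. Write $R=R_\eps$ and fix $\lambda\in(0,1)$. In the confined case let $\ell=\min\{\ell_2,\lambda^{2/\beta}\}$. Otherwise take the minimum of this number and the scale in Proposition~\ref{prop:scalar}.

For $s\le\ell^2$, formula~\eqref{AG} gives $\|u^\eps_s-P_su_0\|\lesssim s^{\beta/2}R$. Hence there are a deterministic ball $B$ and $c>0$ such that $\sigma_1(u_s^\eps)\ge c\mathbf 1_B$ for $s\le c\min\{\ell^2,R^{-2/\beta}\}$. We restrict the integral to these times and apply Proposition~\ref{prop:lower}. Since $1<1/\mu\le2$,
\[
-\log v^\eps\le C_\lambda R^{\Lambda^2\mathbf 1_{\rm u}}(1+\log R)+C\lambda^{1/\mu-1}R^2,
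\]
where $\mathbf 1_{\rm u}=0$ in the confined case and $\mathbf 1_{\rm u}=1$ otherwise. The constant $C$ does not depend on $\lambda$, and the first term is $o(R^2)$. Given $p$, choose $\lambda$ small. The Gaussian tail of $R_\eps$ then gives $\sup_\eps\mathbb E(v^\eps)^{-p}<\infty$, and Fatou's lemma concludes the proof.
\end{proof}

\begin{remark}
The variable $v$ is the derivative of $u^0_t(x)$ in the direction $e$; for gPAM at large times it is the local derivative of~\cite{CFG17}. Since $\|\mathbf Du^0_t(x)\|_{\cH}\ge v/\|e\|_{\cH}$, the inverse Malliavin variance has all moments. For $\nu<1$, Malliavin's criterion~\cite[Section 2.1]{Nua06} then gives a smooth density, although $\sigma$ may vanish.
\end{remark}

Finally we show that the exponent in~\eqref{main1} is optimal.

\begin{proposition}\label{prop:sharp}
Let $\xi$ be as in Example~\ref{ex}. Let $n=m=1$, $f=0$, $u_0=0$, $\sigma(0)=0$ and $\sigma'(0)=1$, so that $u^\eps=0$. Then, for every integer $N\ge Ct$,
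\[
\PP\big(\log\mathcal J_1^0(t)\ge N\big)\ge\tfrac14\exp\big(-C(N/t)^{2-\nu}\big).
\]
\end{proposition}
\begin{proof}
Put $\tau=t/N$. Choose a smooth $\phi$ with $\mathbf 1_{B(0,1)}\le\phi\le\mathbf 1_{B(0,2)}$, and let
\[
\psi(x)=\phi(x/\sqrt\tau),\qquad h_\rho(x)=A\tau^{-1}\eta(\rho)\,\phi\big(x/(4\sqrt\tau)\big).
\]
In case (a), $\eta\ge0$ is a test function equal to $1$ on $[-1,T+1]$. In case (b), $\eta=1$. By scaling, $\|h\|_{\cH}^2\lesssim A^2\tau^{\nu-2}$. For small $\eps$ we have $h_\eps\ge A\tau^{-1}\psi$ on $[0,T]$.

Let $\omega_0\in A_\eps$ and $G_{b,a}=DS_{b,a}(0)$. These operators preserve positivity, and the Jacobian $J$ at $\omega_0+h$ is obtained by adding the potential $h_\eps\ge0$. For $b-a=\tau$, Duhamel's formula and Lemma~\ref{lem:local} give
\[
J_{b,a}\psi\ge\frac A\tau\int_a^bG_{b,\rho}[\psi\,G_{\rho,a}\psi]\dd\rho
\ge\frac A\tau\int_a^bP_{b-\rho}[\psi\,P_{\rho-a}\psi]\dd\rho-CA\tau^{\beta/2}.
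\]
On $B(0,2\sqrt\tau)$ the last integral is at least $c_0\tau$, with $c_0=c_0(d)>0$. Take $A=6/c_0$ and $\tau$ small. Then $J_{b,a}\psi\ge3\psi$ on $\T^d$, and so $\mathcal J^\eps_1(t)\ge3^N$ on $A_\eps+h$.

The Cameron--Martin theorem and the Cauchy--Schwarz inequality give $\PP(A_\eps+h)\ge\PP(A_\eps)^2e^{-\|h\|_{\cH}^2}$. Since $\mathcal J^\eps_1(t)\to\mathcal J^0_1(t)$ in probability, the claim follows.
\end{proof}

For gPAM the Jacobian can therefore fail to have a $p$-th moment when $pt$ is large, in agreement with the eigenvalue tails in~\cite{AC15}. The restriction to small times for $\mathcal J_k^0$ in Corollary~\ref{cor}(1) cannot be removed.

\begin{thebibliography}{CHLT15}
\bibitem[AC15]{AC15} R.~Allez, K.~Chouk. The continuous Anderson Hamiltonian in dimension two. arXiv:1511.02718.
\bibitem[Ale61]{Ale61} V.~M.~Alekseev. An estimate for the perturbations of the solutions of ordinary differential equations. \emph{Vestnik Moskov. Univ. Ser. I Mat. Meh.}, 1961.
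\bibitem[BCCH21]{BCCH21} Y.~Bruned, A.~Chandra, I.~Chevyrev, M.~Hairer. Renormalising SPDEs in regularity structures. \emph{J. Eur. Math. Soc.} 23, 2021.
\bibitem[BGV25]{BGV25} A.~Blessing Neam\c{t}u, M.~Ghani Varzaneh. An integrable bound for semilinear rough partial differential equations with unbounded diffusion coefficients. arXiv preprint, March 2025.
\bibitem[BHZ19]{BHZ19} Y.~Bruned, M.~Hairer, L.~Zambotti. Algebraic renormalisation of regularity structures. \emph{Invent. Math.} 215, 2019.
\bibitem[CDOT21]{CDOT21} X.~Chen, A.~Deya, C.~Ouyang, S.~Tindel. Moment estimates for some renormalized parabolic Anderson models. \emph{Ann. Probab.} 49, 2021.
\bibitem[CFG17]{CFG17} G.~Cannizzaro, P.~K.~Friz, P.~Gassiat. Malliavin calculus for regularity structures: the case of gPAM. \emph{J. Funct. Anal.} 272, 2017.
\bibitem[CFW24]{CFW24} A.~Chandra, G.~L.~Feltes, H.~Weber. A priori bounds for the generalised parabolic Anderson model. arXiv:2402.05544.
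\bibitem[CH16]{CH16} A.~Chandra, M.~Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.
\bibitem[CHLT15]{CHLT15} T.~Cass, M.~Hairer, C.~Litterer, S.~Tindel. Smoothness of the density for solutions to Gaussian rough differential equations. \emph{Ann. Probab.} 43, 2015.
\bibitem[CLL13]{CLL13} T.~Cass, C.~Litterer, T.~Lyons. Integrability and tail estimates for Gaussian rough differential equations. \emph{Ann. Probab.} 41, 2013.
\bibitem[DFJS26]{DFJS26} J.~R.~Dause, P.~K.~Friz, A.~Jentzen, J.~Song. Controlled fields, rough stochastic calculus, and It\^o--Wentzell--Alekseev--Gr\"obner identities. arXiv:2603.05388.
\bibitem[ES26]{ES26} S.~Esquivel, F.~Schwarzfischer. A priori bounds for the generalized parabolic Anderson model in the full subcritical regime. arXiv:2608.22911.
\bibitem[FK22]{FK22} P.~K.~Friz, T.~Klose. Precise Laplace asymptotics for singular stochastic PDEs: the case of 2D gPAM. \emph{J. Funct. Anal.} 283, 2022.
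\bibitem[GL20]{GL20} P.~Gassiat, C.~Labb\'e. Existence of densities for the dynamic $\Phi^4_3$ model. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 2020.
\bibitem[GV26]{GV26} M.~Ghani Varzaneh. Invariant manifolds and stability for singular SPDEs. arXiv:2609.33771.
\bibitem[GVR25]{GVR25} M.~Ghani Varzaneh, S.~Riedel. An integrable bound for rough stochastic partial differential equations with applications to invariant manifolds and stability. \emph{J. Funct. Anal.} 288, 2025.
\bibitem[GX18]{GX18} Y.~Gu, W.~Xu. Moments of 2D parabolic Anderson model. \emph{Asymptot. Anal.} 108, 2018.
\bibitem[Hai14]{Hai14} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} 198, 2014.
\bibitem[HM18]{HM18} M.~Hairer, J.~Mattingly. The strong Feller property for singular stochastic PDEs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54, 2018.
\bibitem[HS24]{HS24} M.~Hairer, R.~Steele. The BPHZ theorem for regularity structures via the spectral gap inequality. \emph{Arch. Ration. Mech. Anal.} 248, 2024.
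\bibitem[Ina14]{Ina14} Y.~Inahama. Malliavin differentiability of solutions of rough differential equations. \emph{J. Funct. Anal.} 267, 2014.
\bibitem[Led96]{Led96} M.~Ledoux. Isoperimetry and Gaussian analysis. In \emph{Lecture Notes in Math.} 1648, Springer, 1996.
\bibitem[MN08]{MN08} C.~Mueller, D.~Nualart. Regularity of the density for the stochastic heat equation. \emph{Electron. J. Probab.} 13, 2008.
\bibitem[Nua06]{Nua06} D.~Nualart. \emph{The Malliavin calculus and related topics}. Second edition, Springer, 2006.
\bibitem[Sch23]{Sch23} P.~Sch\"onbauer. Malliavin calculus and densities for singular stochastic partial differential equations. \emph{Probab. Theory Related Fields} 186, 2023.
\end{thebibliography}
\end{document}
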